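\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\U}{\mathcal U}
\newcommand{\HH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\DeclareMathOperator{\MIN}{MIN}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\diag}{diag}

\title{A Ribe theorem for operator spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

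\begin{document}

\begin{abstract}
We measure a nonlinear map $f$ between operator spaces by comparing the matrices $[a_{ij}(f(x_i)-f(y_j))]$ and $[a_{ij}(x_i-y_j)]$. For linear maps this recovers the completely bounded norm. We prove a Ribe theorem in this setting which holds at all matrix levels at once. It shows, for instance, that an operator space is exact if and only if its finite subsets embed into the compact operators with bounded distortion. We also prove that a separable weakly sequentially complete operator space, such as a separable noncommutative $L_p$-space with $1\le p<\infty$, is determined up to complete $\R$-isomorphism by its coarse structure. In general the theory is not linear: we construct separable operator spaces which are uniformly homeomorphic in this sense and not isomorphic.
\end{abstract}

\maketitle

\section{Introduction}

In this paper $\K$ stands for $\R$ or $\C$, and a \emph{$\K$-operator space} is a closed subspace $X$ of $B(\HH)$ for a $\K$-Hilbert space $\HH$, with the norms that $M_n(X)$ inherits from $B(\HH^n)$. A complex operator space is also a real one, and \emph{linear} will mean $\R$-linear unless we say otherwise. Linear maps act on matrices entry by entry, and we write $Th$ for the image of $h\in M_n(X)$ under $T$.

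Ribe \cite{Ribe76} proved that uniformly homeomorphic Banach spaces have the same finite dimensional subspaces, up to a constant. Local properties of Banach spaces are therefore metric properties, and this is the starting point of the Ribe program (see \cite{Naor}). He also showed that such spaces need not be isomorphic \cite{Ribe84}, so that the theory is truly nonlinear.

Braga and Sinclair \cite{BS} looked for an operator space version of this theory by applying nonlinear maps to matrices entrywise. Braga and Ch\'avez-Dom\'inguez \cite{BCD} then showed, using Hadamard matrices, that a map whose entrywise amplifications are equi-coarse is affine, and they raised the problem of finding a suitable framework. Two substitutes have been studied since. The first uses a sequence of maps, the $n$-th of which is controlled on $n\times n$ matrices \cite{BCD,BCDS,Braga,BO}. These \emph{almost complete} embeddings are weaker than linear ones, but they miss the local properties which involve all matrix sizes. For example, every separable operator space almost completely embeds into an exact one \cite[Section 2.2]{BCDS}. It is also noted in \cite{BCDS} that the differentiation theorem proved there gives no general Ribe theorem, because local reflexivity fails for operator spaces. The second substitute restricts the amplifications to the unit balls of the spaces $M_n(X)$. It preserves a numerical invariant of homogeneous Hilbertian spaces \cite{BCD2} and it has a theory of free spaces \cite{CDD}.

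We take a different route, suggested by the commutator estimates of perturbation theory. We keep a single map and all matrix sizes, but we attach the points to the rows and columns of a matrix instead of to its entries.

\begin{definition}\label{Def}
Let $X$ and $Y$ be operator spaces, $S\subset X$ and $f:S\to Y$. A \emph{configuration} in $S$ consists of a matrix $a\in M_n(\R)$ and points $x_1,\dots,x_n,y_1,\dots,y_n\in S$. Given a configuration, put
\[
\nabla f=\big[a_{ij}\big(f(x_i)-f(y_j)\big)\big]\in M_n(Y),
\]
so that $\nabla\Id=[a_{ij}(x_i-y_j)]\in M_n(X)$. Let
\[
\omega_f(t)=\sup\{\|\nabla f\| : \|a\|\le1,\ \|\nabla\Id\|\le t\},
\]
the supremum being over configurations of all sizes. We call $f$ \emph{operator coarse} if $\omega_f$ is finite, \emph{operator uniformly continuous} if $\lim_{t\to0}\omega_f(t)=0$, and \emph{operator $L$-Lipschitz} if $\|\nabla f\|\le L\|\nabla\Id\|$ for all configurations. The \emph{operator distortion} of an injective $f$ is the product of the best operator Lipschitz constants of $f$ and $f^{-1}$.
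\end{definition}

The corresponding embeddings and equivalences are defined as usual (see Section~\ref{SecPrelim}). For $X=Y=\R$ we have $\nabla f=f(A)a-af(B)$ with $A$ and $B$ diagonal, and we recover the classical operator Lipschitz functions and commutator moduli of continuity \cite{AP12,AP16}. In particular there are many nonlinear examples, such as $\sin x$. For a linear map the operator Lipschitz constant is exactly the completely bounded norm (Proposition~\ref{PropLinear}). Our main result is the following.

\begin{theorem}\label{ThmRibe}
Let $X$ and $Y$ be $\K$-operator spaces, and suppose that every finite subset of $X$ embeds into $Y$ with operator distortion at most $D$. Then for every finite dimensional $\R$-subspace $E\subset X$, every $n\in\N$ and every $\eps>0$ there are linear maps $T_1,\dots,T_N:E\to Y$ with $\|T_k\|_\cb\le D+\eps$ such that
\begin{enumerate}
\item $\|h\|\le\|T_1h\|$ for all $h\in M_n(E)$, and
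\item $\|h\|\le\max_k\|T_kh\|$ for all $m\in\N$ and all $h\in M_m(E)$.
\end{enumerate}
If $Y$ is superreflexive, one can take $N=1$.
\end{theorem}

The hypothesis holds for some $D$ whenever $X$ operator coarsely embeds into $Y$, and so whenever $X$ and $Y$ are operator uniformly homeomorphic. The maps $T_k$ take values in $Y$ itself and are controlled at all levels, so the failure of local reflexivity is not an obstacle.

\begin{corollary}\label{CorRibe}
Under the hypothesis of Theorem~\ref{ThmRibe} the following hold.
\begin{enumerate}[(a)]
\item $X$ completely $\R$-isomorphically embeds into an ultrapower of $Y$, with constant $D$.
\item If $Y$ is exact, then so is $X$.
\item If $X$ or $Y$ is exact, or if $Y$ is superreflexive, then the finite dimensional subspaces of $X$ are completely $\R$-isomorphic to subspaces of $Y$ with a uniform constant.
\end{enumerate}
In particular, an operator space is exact if and only if its finite subsets embed into the compact operators on $\ell_2$ with uniformly bounded operator distortion.
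\end{corollary}

For equivalences we can go well beyond the local structure.

\begin{theorem}\label{ThmRigid}
Let $Y$ be a separable weakly sequentially complete operator space. Every operator space which is operator coarsely equivalent to $Y$ is completely $\R$-isomorphic to $Y$.
\end{theorem}

This applies to all separable reflexive operator spaces and to all separable preduals of von Neumann algebras \cite[Corollary III.5.2]{Takesaki}, hence to every separable noncommutative $L_p$-space with $1\le p<\infty$. The Banach space analogue is false, even for uniformly convex spaces \cite{AL}. Our last result shows that weak sequential completeness cannot be omitted, and that the theory does not reduce to the linear one.

\begin{theorem}\label{ThmExample}
There are separable $\K$-operator spaces $X$ and $Y$ which are operator uniformly homeomorphic and are not isomorphic as real Banach spaces. There is also an operator uniformly homeomorphic separable pair such that $X$ and $Y$ are isomorphic as Banach spaces, but $X$ does not almost completely $\R$-isomorphically embed into $Y$.
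\end{theorem}

The second assertion may be compared with the main result of \cite{BO}, where the equivalence is given by a sequence of maps, each controlled on a bounded set and at one matrix level.

Several ideas below come from earlier work. In Section~\ref{SecMain} we test $f$ against regularized operators of Dirac type; that a commutator with a Dirac operator computes a gradient is the basis of Connes' metric geometry \cite{Connes}. The passage from finite sets to linear maps is in the spirit of Bourgain's discretization theorem \cite{Bourgain}, and it ends with a variant of an argument of Heinrich and Mankiewicz \cite{HM}. Scalar operator Lipschitz functions are differentiable at every point, by a theorem of Johnson and Williams \cite{JW}, and also at infinity (see \cite{AP16}). Section~\ref{SecRigid} extends this to our maps and adds a chain rule for \emph{weak} derivatives. Section~\ref{SecExample} follows Kalton's method of nonlinear sections of quotient maps \cite{Kalton}. His sections take values in $\ell_1$-sums, which Theorem~\ref{ThmRigid} forces us to replace by a space of James type.

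\section{Preliminaries}\label{SecPrelim}

\subsection{Operator spaces}
We refer to \cite{Pisier} for operator spaces and to \cite{Ruan} for the real case. A linear functional $\phi:X\to\R$ satisfies $\|\phi\|_\cb=\|\phi\|$. The bidual is normed by $M_n(X^{**})=M_n(X)^{**}$, so its matrix norms are weak$^*$ lower semicontinuous. Direct sums are $\ell_\infty$-sums. For a real Banach space $Z$, the space $\MIN(Z)$ has the norms $\|h\|=\sup_\phi\|\phi h\|$, where $\phi$ ranges over any norming subset of the unit ball of $Z^*$. A $\K$-operator space is \emph{exact} if, for some $\lambda$, each of its finite dimensional subspaces is $\lambda$-completely $\K$-isomorphic to a subspace of some $M_k(\K)$. Following \cite{BCD}, $X$ \emph{almost completely $\R$-isomorphically embeds} into $Y$ if there is $K$ such that, for each $n$, some linear $u:X\to Y$ satisfies $\|h\|\le\|uh\|\le K\|h\|$ on $M_n(X)$.

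\subsection{Nonlinear maps}
Given a configuration, write $f(\bx)=\diag(f(x_i))$ and $f(\by)=\diag(f(y_j))$. Then $\nabla f=f(\bx)a-af(\by)$, and so $\|\nabla f\|\le2\|a\|\sup\|f\|$. Hence bounded maps are operator coarse, and uniform limits of operator uniformly continuous maps are operator uniformly continuous. All three classes in Definition~\ref{Def} are closed under sums and compositions.

A map $f:X\to Y$ is an \emph{operator coarse embedding} if for each $r>0$ there is $s>0$ such that, for configurations with $\|a\|\le1$, if one of $\|\nabla f\|$ and $\|\nabla\Id\|$ is at most $r$ then the other is at most $s$. It is an \emph{operator coarse equivalence} if it is operator coarse and there is an operator coarse $g:Y\to X$ such that $g\circ f-\Id$ and $f\circ g-\Id$ are bounded. In this case $f$ is also an operator coarse embedding. An \emph{operator uniform homeomorphism} is a bijection $f$ such that $f$ and $f^{-1}$ are operator uniformly continuous.

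\begin{proposition}\label{PropBasic}
Let $f:X\to Y$ be a map between operator spaces.
\begin{enumerate}[(a)]
\item If $\omega_f(t)<\infty$ for some $t>0$, then there are $L,C\ge0$ such that
\begin{equation}\label{EqCoarse}
\|\nabla f\|\le L\|\nabla\Id\|+C\|a\|\quad\text{for all configurations.}
\end{equation}
In particular, operator uniformly continuous maps are operator coarse.
\item If $f$ is an operator coarse embedding, then the finite subsets of $X$ embed into $Y$ with uniformly bounded operator distortion.
\end{enumerate}
\end{proposition}

\begin{proof}
For (a), divide $a$ by $\max\{\|a\|,\|\nabla\Id\|/t\}$. For (b), the same scaling gives \eqref{EqCoarse} and also $\|\nabla\Id\|\le L'\|\nabla f\|+C'\|a\|$. The map $x\mapsto f(tx)/t$ satisfies both inequalities with $C/t$ and $C'/t$ in place of $C$ and $C'$. Consider a configuration in a finite set $S$. We may put $a_{ij}=0$ whenever $x_i=y_j$, since this changes neither $\nabla f$ nor $\nabla\Id$. For distinct $p,q\in S$, the block of $a$ where $x_i=p$ and $y_j=q$ has norm at most $\|\nabla\Id\|/\|p-q\|$. So $\|a\|\le c_S\|\nabla\Id\|$ with $c_S$ depending only on $S$. For large $t$, the map $f(t\,\cdot)/t$ therefore has operator distortion at most $LL'+1$ on $S$.
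\end{proof}

\subsection{Hilbert matrices}
Let $c_N\in M_N(\R)$ have entries $1/(i-j)$ off the diagonal and $0$ on it, and let $c_N^-$ be its lower triangular part. Hilbert's inequality says that $\|c_N\|\le\pi$, while testing on a constant vector shows that $\|c_N^-\|\to\infty$. Thus, for $\alpha,\beta\in\R$,
\begin{equation}\label{EqHilbert}
\sup_N\|\beta c_N+(\alpha-\beta)c_N^-\|<\infty\quad\Longrightarrow\quad\alpha=\beta.
\end{equation}
This classical fact will play the part that Hadamard matrices play in \cite{BCD}.

\section{The main result}\label{SecMain}

Fix a $d$-dimensional $\R$-subspace $E\subset X$ and identify it with $\R^d$ by means of an Auerbach basis $e_1,\dots,e_d$. Every $h\in M_n(E)$ can be written as
\[
h=\sum_{k=1}^db_k\otimes e_k,\qquad b_k\in M_n(\R),\quad\|b_k\|\le\|h\|.
\]
Hence $\|T\|_\cb\le d\|T\|$ for every linear map $T$ on $E$. Let $B_r$ be the open ball of radius $r$ in $E$. Fix a smooth even function $\xi$ with compact support in $B_1$ and $\int\xi^2=1$, and let $\rho_r(p)=r^{-d}\xi(p/r)^2$. The derivative of $F:E\to Y$ at $p$ is denoted by $F'(p)$, so that $F'(p)h=\sum_kb_k\otimes\partial_kF(p)$.

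Let $Y\subset B(\HH)$, let $a$ be a bounded operator on $L_2(\R^d;\R^n)$, let $B$ be a ball, and let $F:B\to Y$ be bounded and either simple or continuous. We write $[a,F]_B$ for the commutator, on $L_2(B;\HH^n)$, of the compression of $a\otimes1$ with multiplication by $F$. Clearly $\|[a,F]_B\|\le2\|a\|\sup_B\|F\|$.

\begin{lemma}\label{LemTransfer}
Let $S$ be a finite subset of an operator space and $\nu:B\to S$ a Borel map. If $f:S\to Y$ is operator $L$-Lipschitz, then $\|[a,f\circ\nu]_B\|\le L\|[a,\nu]_B\|$.
\end{lemma}

\begin{proof}
Choose an orthonormal basis of $L_2(B;\R^n)$ each of whose vectors is supported in a single fiber of $\nu$. In this basis, corresponding finite sections of the two commutators are $-\nabla f$ and $-\nabla\Id$ for a configuration in $S$.
\end{proof}

The next lemma produces an operator $a$ whose commutators detect a given matrix $h$. It is essential that $K$ depends on neither $h$ nor $n$.

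\begin{lemma}\label{LemDirac}
For $0<\eps<1$ there is $K=K(E,\eps)>0$ with the following property. For every $n$, every $h\in M_n(E)$ of norm one and every $\tau>0$, there is an operator $a$ on $L_2(\R^d;\R^n)$ with $\|a\|\le1/\tau$ such that, for any operator space $Y$:
\begin{enumerate}[(a)]
\item If $F:E\to Y$ is linear, or smooth and compactly supported, then for every ball $B$
\[
\|[a,F]_B\|\le\sup_p\|F'(p)h\|+\eps\Lip(F).
\]
\item If $F:B_r\to Y$ is bounded and either simple or continuous, then
\[
\|(\rho_r*F)'(0)h\|\le\|[a,F]_{B_r}\|+K\tau^2r^{-3}\sup_{B_r}\|F\|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A=\sum_kb_k\otimes\partial_k$, so that $A^*=-\sum_kb_k^*\otimes\partial_k$. For $t>0$ put
\[
J_t=(1+t^2A^*A)^{-1},\qquad\tilde J_t=(1+t^2AA^*)^{-1},\qquad W_t=tAJ_t.
\]
Then $\|J_t\|,\|\tilde J_t\|\le1$ and $\|W_t\|\le1/2$. These operators are Fourier multipliers whose symbols have polynomially bounded derivatives, so they preserve the Schwartz space. With $\Lambda=d/\eps$, define
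\[
a=\frac1\Lambda\int_\tau^{\tau e^\Lambda}AJ_t\,\frac{dt}t .
\]
Since $\|AJ_t\|\le1/(2t)$, we have $\|a\|\le1/\tau$.

(a) Multiplication by $F$ preserves the Schwartz space, on which $[A,F]$ is multiplication by $F'(\cdot)h$. Also $[A^*,F]$ is multiplication by $-\sum_kb_k^*\otimes\partial_kF$, which has norm at most $d\Lip(F)$. From
\[
[J_t,F]=-t^2J_t\big(A^*[A,F]+[A^*,F]A\big)J_t\quad\text{and}\quad1-t^2AJ_tA^*=\tilde J_t
\]
we obtain
\[
[AJ_t,F]=\tilde J_t[A,F]J_t-W_t[A^*,F]W_t .
\]
The first term has norm at most $\sup_p\|F'(p)h\|$. The second becomes small after averaging. Indeed, $\int_0^\infty t(1+t^2)^{-2}dt=1/2$, so the spectral theorem gives
\[
\int_0^\infty W_t^*W_t\,\frac{dt}t\le\frac12\quad\text{and}\quad\int_0^\infty W_tW_t^*\,\frac{dt}t\le\frac12 .
\]
By the Cauchy--Schwarz inequality, the second term contributes at most $d\Lip(F)/(2\Lambda)$ to $\|[a,F]\|$. Compressing to $B$ gives (a).

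(b) Extend $F$ by zero, put $\xi_r=r^{-d/2}\xi(\cdot/r)$, and let $\iota:\HH^n\to L_2(\R^d;\HH^n)$ be the isometry $v\mapsto\xi_rv$. The compression of $[a,F]_{B_r}$ by $\iota$ is $(a^*\iota)^*F\iota-\iota^*F(a\iota)$. With $A$ in place of $a$, this expression equals
\[
-\sum_kb_k\otimes\int2\xi_r(\partial_k\xi_r)F=(\rho_r*F)'(0)h .
\]
It remains to compare $a$ with $A$. We have
\[
A-AJ_t=t^2\tilde J_tAA^*A\quad\text{and}\quad(A-AJ_t)^*=t^2J_tA^*AA^* .
\]
Since $\|b_k\|\le1$, both $\|AA^*A\iota\|$ and $\|A^*AA^*\iota\|$ are at most $K_0r^{-3}$, where $K_0=\sum_{k,l,m}\|\partial_k\partial_l\partial_m\xi\|_2$. So (b) holds with $K=2K_0e^{2\Lambda}$.
\end{proof}

The simplest use of the lemma is the following.

\begin{proposition}\label{PropLinear}
A linear map $T:X\to Y$ is operator $L$-Lipschitz if and only if $\|T\|_\cb\le L$.
\end{proposition}

\begin{proof}
One direction is clear, since $\nabla T=T(\nabla\Id)$. Suppose that $T$ is operator $L$-Lipschitz, let $h\in M_n(E)$ have norm one, and let $a$ be given by Lemma~\ref{LemDirac}. Approximating the identity of $B_1$ uniformly by simple maps, we get from Lemma~\ref{LemTransfer} and Lemma~\ref{LemDirac}(a) that
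\[
\|[a,T]_{B_1}\|\le L\|[a,\Id]_{B_1}\|\le L(1+\eps).
\]
By Lemma~\ref{LemDirac}(b), $\|Th\|\le L(1+\eps)+K\tau^2L$. Let $\tau\to0$ and then $\eps\to0$.
\end{proof}

We now treat a nonlinear map defined on a finite net.

\begin{proposition}\label{PropNet}
Given $D\ge1$ and $0<\eps<1$, there are $\delta>0$ and $R\ge1$ with the following property. Let $S\subset E$ be finite and let $f:S\to Y$ satisfy
\begin{equation}\label{EqBiLip}
\|\nabla\Id\|\le\|\nabla f\|\le D\|\nabla\Id\|\quad\text{for all configurations in }S.
\end{equation}
Let $p\in E$ and $s>0$, let $\nu:p+B_{(R+1)s}\to S$ be a Borel map with $\|\nu(q)-q\|\le\delta s$ for all $q$, and put $G=\rho_s*(f\circ\nu)$ on $p+B_{Rs}$. Then
\begin{enumerate}[(a)]
\item $\|G'(q)\|_\cb\le D+\eps$ for all $q\in p+B_{Rs}$, and
\item $\sup_{q\in p+B_{Rs}}\|G'(q)h\|\ge(1-\eps)\|h\|$ for all $n$ and all $h\in M_n(E)$.
\end{enumerate}
\end{proposition}

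\begin{proof}
Replacing $f$ by $f(p+s\,\cdot)/s$, we may assume that $p=0$ and $s=1$. Put $\eta=\eps/(20D)$, $K=K(E,\eta)$ and $F=f\circ\nu$, and fix $h$ of norm one. We will take $\delta\le1/2$, so that $\|F(q)-F(q')\|\le2D$ whenever $\|q-q'\|\le1$.

(a) Define $\tau$ by $K\tau^2=\eta$, put $\delta=\min\{1/2,\eta\tau\}$, and let $a$ be given by Lemma~\ref{LemDirac}. After a translation we may assume that $q=0$ and $F(0)=0$. Lemmas~\ref{LemTransfer} and~\ref{LemDirac} give
\begin{align*}
\|G'(0)h\|&\le\|[a,F]_{B_1}\|+2D\eta\le D\|[a,\nu]_{B_1}\|+2D\eta\\
&\le D\|[a,\Id]_{B_1}\|+4D\eta\le D+5D\eta .
\end{align*}

(b) This time let $a$ correspond to $\tau=1/\eta$, and choose $r\ge1$ with $K\tau^2r^{-2}\le\eta$. Choose a smooth compactly supported $\chi:E\to[0,1]$ which equals $1$ on $B_r$ and satisfies $\|q\|\,\|\chi'(q)\|\le\eta$ for all $q$. A fixed cutoff function of a small multiple of the logarithm of the Euclidean norm will do. Let $R$ be such that the support of $\chi$ lies in $B_R$.

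We apply Lemma~\ref{LemDirac}(b) to the identity, then Lemma~\ref{LemTransfer} to $f^{-1}$, and then the bound $\|F-G\|\le2D$. This yields
\[
1\le\|[a,\Id]_{B_r}\|+\eta\le\|[a,F]_{B_r}\|+2\eta\le\|[a,G]_{B_r}\|+6D\eta .
\]
Let $\tilde G=\chi\cdot(G-G(0))$, so that $[a,\tilde G]_{B_r}=[a,G]_{B_r}$. By (a), $\|G(q)-G(0)\|\le2D\|q\|$ on $B_R$. Hence $\tilde G'(q)-\chi(q)G'(q)$ is a map of rank at most one whose norm, and therefore whose cb norm, is at most $2D\eta$. In particular $\Lip(\tilde G)\le3D$. Lemma~\ref{LemDirac}(a) now gives
\[
\|[a,G]_{B_r}\|\le\sup_{q\in B_R}\|G'(q)h\|+5D\eta,
\]
and (b) follows because $11D\eta\le\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmRibe}]
For $j\in\N$ choose a finite set $S_j\subset E$ containing $0$ and a Borel map $\nu_j:E\to S_j$ with $\|\nu_j(p)-p\|\le1/j$ on $B_j$. By hypothesis there is $f_j:S_j\to Y$ which satisfies \eqref{EqBiLip} and $f_j(0)=0$. Put $F_j=f_j\circ\nu_j$ and $T_j(p,s)=(\rho_s*F_j)'(p)$. For fixed $p$, $s$ and $\eps$, Proposition~\ref{PropNet} applies for all large $j$.

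Let $\U$ be a nonprincipal ultrafilter on $\N$ and let $Y^\U$ be the ultrapower. On $B_j$ we have $\|F_j(p)-F_j(q)\|\le D(\|p-q\|+2/j)$. So $F(p)=(F_j(p))_\U$ defines a $D$-Lipschitz map $E\to Y^\U$, and approximation by Riemann sums shows that
\[
T(p,s):=(\rho_s*F)'(p)=(T_j(p,s))_\U .
\]
For fixed $s$, the maps $p\mapsto T_j(p,s)$ are equi-Lipschitz on bounded sets. Hence suprema over bounded sets of $p$ commute with limits along $\U$. With $R=R(\eps)$ as in Proposition~\ref{PropNet}, it follows that for all $p$, $s$ and $h$
\begin{equation}\label{EqSup}
\sup_{q\in p+B_{Rs}}\|T(q,s)h\|\ge(1-\eps)\|h\| .
\end{equation}

We claim that for each $h\in M_n(E)$,
\begin{equation}\label{EqAE}
\liminf_{s\to0}\|T(p,s)h\|\ge\|h\|\quad\text{for almost every }p\in E.
\end{equation}
Let $\Phi$ be a countable subset of the unit ball of $M_n(Y^\U)^*$ which norms the separable space $M_n(\overline{\mathrm{span}}\,F(E))$. For $\phi\in\Phi$ let $g_\phi=\sum_k\partial_k\phi(b_k\otimes F)$, and put $u=\sup_\phi|g_\phi|\in L_\infty(\R^d)$. Then $\phi(T(p,s)h)=(\rho_s*g_\phi)(p)$, and so $\|T(q,s)h\|\le(\rho_s*u)(q)$. If $p$ is a Lebesgue point of $u$, then $(\rho_s*u)(q)\to u(p)$ as $s\to0$, uniformly for $q\in p+B_{Rs}$. Since \eqref{EqSup} holds for every $\eps$, we get $u(p)\ge\|h\|$. If $p$ is also a Lebesgue point of every $g_\phi$, then $\liminf_{s\to0}\|T(p,s)h\|\ge u(p)$. This proves \eqref{EqAE}.

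Now fix a small $\eps>0$ and a finite $\eps$-net in the unit sphere of $M_n(E)$. By \eqref{EqAE} there are $p$ and $s$ such that $\|T(p,s)h\|>1-\eps$ on this net. Choose $j$ such that $T_j(p,s)$ has the same property and Proposition~\ref{PropNet} applies. The set $\{T_j(q,s):q\in p+B_{Rs}\}$ is relatively compact. Let $T_1,\dots,T_N$ be an $(\eps/d)$-net of it in the operator norm, with $T_1=T_j(p,s)$. Then $\|T_k\|_\cb\le D+\eps$, and
\[
\|T_1h\|\ge\big(1-\eps-(D+\eps)\eps\big)\|h\|\ \text{ on }M_n(E),\qquad\max_k\|T_kh\|\ge(1-2\eps)\|h\|\ \text{ on every }M_m(E).
\]
As $\eps$ is arbitrary, rescaling gives the first assertion.

If $Y$ is superreflexive, then $Y^\U$ is reflexive and $F$ is Fr\'echet differentiable almost everywhere \cite[Chapter 6]{BL}. We may therefore choose $p$ above to be a point of differentiability. Then $T(q,s)\to F'(p)$ as $s\to0$, uniformly for $q\in p+B_{Rs}$. For small $s$ and a set of $j$ belonging to $\U$, we thus have $\|T_j(q,s)-T_j(p,s)\|\le\eps/d$ for all these $q$. So the net can be taken to be $\{T_1\}$.
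\end{proof}

\begin{proof}[Proof of Corollary~\ref{CorRibe}]
(a) For each pair $(E,n)$ take the map $T_1$ corresponding to $\eps=1/n$. These maps induce the required embedding into the ultrapower along an ultrafilter refining the order filter on the set of pairs.

(b) Let $Y$ be exact with constant $\lambda$, and let $E$ be a finite dimensional $\K$-subspace of $X$. The ranges of the maps $T_k$ lie in a finite dimensional $\K$-subspace of $Y$. So Theorem~\ref{ThmRibe}(2) gives a linear map $T:E\to M_l(\K)$, for some $l$, with $\|h\|\le\|Th\|\le\lambda(D+1)\|h\|$ at all levels. This settles the real case. If $\K=\C$, we argue as in \cite[Proposition 4.5]{BCD}. Put $T_\pm x=\frac12(Tx\mp iT(ix))$, so that $T=T_++T_-$. Then $x\mapsto(T_+x,\overline{T_-x})$ is a $\C$-linear embedding into $M_l(\C)\oplus M_l(\C)$ with constant at most $2\lambda(D+1)$.

(c) The superreflexive case is part of Theorem~\ref{ThmRibe}. In the other cases $X$ is exact by (b), say with constant $\lambda$. As $M_l(\C)\subset M_{2l}(\R)$, there are $n$ and a linear map $u:E\to M_n(\R)$ with $\|h\|\le\|uh\|\le\lambda\|h\|$ at all levels. Take $T_1$ for this $n$. By Smith's lemma \cite[Proposition 1.12]{Pisier}, whose proof is the same over $\R$, the cb norm of $uT_1^{-1}$ is attained at level $n$. It is therefore at most $\lambda$, and so $\|T_1^{-1}\|_\cb\le\lambda$.

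The last assertion follows from (b), since the compact operators are exact and contain every $M_l(\K)$.
\end{proof}

\begin{question}
Can one always take $N=1$ in Theorem~\ref{ThmRibe}, perhaps with a larger constant? We do not know this even when $X$ and $Y$ are operator coarsely equivalent.
\end{question}

\section{Rigidity of coarse equivalences}\label{SecRigid}

In this section $f:X\to Y$ satisfies \eqref{EqCoarse} and $f(0)=0$. Put $f^t(x)=f(tx)/t$, so that $\|f^t(x)\|\le L\|x\|+C/t$. We study the limit $t\to\tau$ in two cases at once: either $\tau=\infty$, or $\tau=0$ and $C=0$.

For $N$-tuples $u$ and $v$ of vectors, let $\Delta(u,v)$ be the matrix whose $(i,j)$ entry is $u_i/(i-j)$ if $i>j$, is $v_j/(i-j)$ if $i<j$, and is $0$ if $i=j$. A single vector will stand for the constant tuple. Thus $\Delta(x,x)=c_N\otimes x$, and $\Delta(\alpha,\beta)=\beta c_N+(\alpha-\beta)c_N^-$ for scalars $\alpha,\beta$. We call positive numbers $s_1<t_1<s_2<\dots<s_N<t_N$ \emph{$\theta$-separated} if each is at most $\theta$ times the next and, when $\tau=\infty$, also $s_1\ge1/\theta$.

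\begin{lemma}\label{LemTriangle}
Fix $N$ and $M$. As $\theta\to0$,
\[
\big\|\Delta\big((f^{s_i}(u_i))_i,(f^{t_j}(v_j))_j\big)\big\|\le L\|\Delta(u,v)\|+o(1),
\]
uniformly over $\theta$-separated scales and vectors $u_i,v_j\in X$ of norm at most $M$.
\end{lemma}

\begin{proof}
Apply \eqref{EqCoarse} with $x_i=s_iu_i$, $y_j=t_jv_j$, $a_{ii}=0$ and $a_{ij}=1/((i-j)(s_i-t_j))$ for $i\ne j$. The vector $(s_iu_i-t_jv_j)/(s_i-t_j)$ is within $O(\theta)$ of $u_i$ if $i>j$, and of $v_j$ if $i<j$. So $\nabla\Id=\Delta(u,v)+O(\theta)$. The same computation applies to $\nabla f$, because $f(x_i)=s_if^{s_i}(u_i)$ and $f(y_j)=t_jf^{t_j}(v_j)$. Finally, $C\|a\|=O(C/s_1)=O(\theta)$.
\end{proof}

\begin{proposition}\label{PropChain}
\begin{enumerate}[(a)]
\item For every $x\in X$, the weak$^*$ limit $f^\tau(x)=\lim_{t\to\tau}f^t(x)$ exists in $Y^{**}$. The map $f^\tau:X\to Y^{**}$ is operator $L$-Lipschitz. If $Y$ is weakly sequentially complete, then $f^\tau$ takes values in $Y$.
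\item Let $g:Y\to Z$ satisfy the same assumptions as $f$, with constants $L'$ and $C'$. If $f^\tau(x)\in Y$, then $(g\circ f)^\tau(x)=g^\tau(f^\tau(x))$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Let $\phi\in Y^*$ have norm one, and let $\alpha$ and $\beta$ be cluster values of $\phi(f^t(x))$ as $t\to\tau$. Given $N$ and $\theta$, there are $\theta$-separated scales such that each $\phi(f^{s_i}(x))$ is within $\theta$ of $\alpha$ and each $\phi(f^{t_j}(x))$ is within $\theta$ of $\beta$. They are chosen in increasing order if $\tau=\infty$ and in decreasing order if $\tau=0$. Applying Lemma~\ref{LemTriangle} to $\phi\circ f$ and letting $\theta\to0$, we get $\|\Delta(\alpha,\beta)\|\le\pi L\|x\|$. By \eqref{EqHilbert}, $\alpha=\beta$, so the limit exists. The map $f^t$ satisfies \eqref{EqCoarse} with constants $L$ and $C/t$, and the second assertion follows by weak$^*$ lower semicontinuity. The third is clear.

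(b) Put $v=f^\tau(x)$, let $\phi\in Z^*$ have norm one, and let $\alpha$ and $\beta$ be the values of $(g\circ f)^\tau(x)$ and $g^\tau(v)$ at $\phi$. Fix $N$ and $\theta$. Since $f^t(x)\to v$ weakly, Mazur's theorem shows that every neighborhood of $\tau$ contains a finite set $I$ such that some convex combination of the vectors $f^t(x)$, $t\in I$, is within $\theta$ of $v$. Choose successively numbers $s_i$ and sets $I_j$ of this kind so that $s_1<t_1<\dots<s_N<t_N$ is $\theta$-separated for every choice of $t_j\in I_j$. Choose them so close to $\tau$ that
\begin{equation}\label{EqClose}
|\phi((g\circ f)^{s_i}(x))-\alpha|\le\theta\quad\text{and}\quad|\phi(g^t(v))-\beta|\le\theta\ \text{ for }t\in I_j .
\end{equation}
Put $u_i=f^{s_i}(x)$. By Lemma~\ref{LemTriangle}, for every choice of $t_j\in I_j$,
\[
\big\|\Delta\big(u,(f^{t_j}(x))_j\big)\big\|\le\pi L\|x\|+o(1).
\]
We average over these choices, keeping $u$ fixed. Since $\Delta$ is affine in each variable, we obtain
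\[
\|\Delta(u,v)\|\le\pi L\|x\|+o(1).
\]
Now apply Lemma~\ref{LemTriangle} to $\phi\circ g$, the tuple $u$ and the constant tuple $v$, with any choice of $t_j\in I_j$. Note that $g^{s_i}(u_i)=(g\circ f)^{s_i}(x)$. Using \eqref{EqClose} and letting $\theta\to0$, we get $\|\Delta(\alpha,\beta)\|\le\pi LL'\|x\|$. So $\alpha=\beta$ by \eqref{EqHilbert}.
\end{proof}

If $F:X\to Y$ is operator Lipschitz and $p\in X$, we can apply the proposition with $\tau=0$ to $F(p+\cdot)-F(p)$. Denote the resulting map $X\to Y^{**}$ by $F_p$. Part (b) says that $(G\circ F)_p=G_{F(p)}\circ F_p$ whenever $G$ is operator Lipschitz and $F_p$ takes values in $Y$. We do not claim that $f^\infty$ or $F_p$ is always linear, so the proof below differentiates twice.

\begin{proof}[Proof of Theorem~\ref{ThmRigid}]
Let $f:X\to Y$ and $g:Y\to X$ witness the equivalence. We may assume that they vanish at $0$. Let $L$ and $L'$ be their multiplicative constants in \eqref{EqCoarse}. By Proposition~\ref{PropChain}(a), the maps $F=f^\infty:X\to Y$ and $G=g^\infty:Y\to X^{**}$ are operator Lipschitz with constants $L$ and $L'$. Since $g\circ f-\Id$ is bounded, $(g\circ f)^\infty=\Id_X$, and the chain rule gives $G\circ F=\Id_X$. In particular $F$ is a bi-Lipschitz embedding, so $X$ is separable.

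Let $j:Y\to\ell_2$ be an injective bounded linear map. The Lipschitz map $j\circ F$ is G\^ateaux differentiable at some point $p\in X$ \cite[Theorem 6.42]{BL}. The map $F_p$ takes values in $Y$, and $j\circ F_p$ is the derivative of $j\circ F$ at $p$. So $F_p$ is linear. With $q=F(p)$, the chain rule gives $G_q\circ F_p=\Id_X$. Hence $\|x\|\le L'\|F_px\|$, and $X$ is isomorphic to a subspace of $Y$.

Therefore $X$ is weakly sequentially complete as well, and both $G$ and $G_q$ take values in $X$. We may now use the chain rule in the other order. At infinity it gives $F\circ G=\Id_Y$. At $q$ it then gives $F_p\circ G_q=\Id_Y$, because $G(q)=p$. Thus $F_p$ is a linear bijection with inverse $G_q$. By Proposition~\ref{PropLinear}, $\|F_p\|_\cb\le L$ and $\|F_p^{-1}\|_\cb\le L'$.
\end{proof}

\section{A nonlinear equivalence}\label{SecExample}

We work over $\R$ until the last paragraph of the proof of Theorem~\ref{ThmExample}. Let $H$ be $\ell_2$, with norm $|\cdot|$ and coordinates $x(m)$, and with the operator space structure $R\cap C$. That is, for $h=\sum_mh_m\otimes e_m$, the norm $\|h\|$ is the maximum of
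\[
\|h\|_{\rm row}=\Big\|\sum_mh_mh_m^*\Big\|^{1/2}\quad\text{and}\quad\|h\|_{\rm col}=\Big\|\sum_mh_m^*h_m\Big\|^{1/2}.
\]
We will construct a completely bounded map $Q:Z\to H$ which has an operator uniformly continuous right inverse, although every bounded operator $\ell_2\to Z$ is compact.

Given a configuration in $H$, we write $h=\nabla\Id$, $\alpha_m=\diag(x_i(m))$ and $\beta_m=\diag(y_j(m))$. For scalar functions we have
\[
\nabla(\phi\psi)=(\nabla\phi)\psi(\by)+\phi(\bx)\nabla\psi\quad\text{and}\quad\nabla(1/\phi)=-\phi(\bx)^{-1}(\nabla\phi)\phi(\by)^{-1}.
\]
The first rule remains valid when one of the factors is vector valued.

\subsection{A section on bounded sets}
Let $W=(\bigoplus_m\ell_2^m)_{\ell_1}$ and let $P:W\to H$ be the contraction which adds the coordinates, where $\ell_2^m=\mathrm{span}\{e_1,\dots,e_m\}$.

\begin{lemma}\label{LemSection}
There is $s:H\to\MIN(W)$ which is operator uniformly continuous on bounded sets and satisfies $Ps(x)=x$ and $\|s(x)\|\le3|x|$.
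\end{lemma}

\begin{proof}
Put $q_k=q_k(x)=\sum_{m\ge k}x(m)^2$. For $\delta\ge0$, let the $m$-th coordinate of $s_\delta(x)$ be
\[
x(m)^2\sum_{k\le m}\frac{x(k)}{q_k+\delta}\,e_k,
\]
understood as $0$ if $x(m)=0$, and let $s=s_0$. If $x(m)\ne0$, then
\[
\sum_{k\le m}\frac{x(k)^2}{q_k^2}\le\sum_{k<m}\Big(\frac1{q_{k+1}}-\frac1{q_k}\Big)+\frac1{q_m}\le\frac2{q_m}.
\]
Since $x(m)^2=q_m-q_{m+1}$, and $\frac1{q_k}-\frac1{q_k+\delta}\le\frac1{q_k}\cdot\frac\delta{q_m+\delta}$ for $k\le m$, it follows that
\[
\|s(x)\|\le\sqrt2\int_0^{|x|^2}\frac{dt}{\sqrt t}\le3|x|\quad\text{and}\quad\|s(x)-s_\delta(x)\|\le\sqrt2\int_0^\infty\frac{\delta\,dt}{\sqrt t\,(t+\delta)}=\pi\sqrt{2\delta}.
\]
Exchanging the order of summation shows that $Ps(x)=x$. The map $s$ is positively homogeneous. So it suffices to show that $s_\delta$ is operator Lipschitz on the unit ball for each $\delta>0$.

Let $\phi_m$ be operator $1$-Lipschitz functions on the unit ball which are bounded by $1$, and let $|c|\le1$. We claim that the functions
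\[
\sum_mc(m)x(m)\phi_m(x)\quad\text{and}\quad\sum_mx(m)^2\phi_m(x)
\]
are bounded by $1$ and operator $3$-Lipschitz. Indeed, applying $\nabla$ to them gives
\[
\sum_mc(m)\big(h_m\phi_m(\by)+\alpha_m\nabla\phi_m\big)\quad\text{and}\quad\sum_m\big(h_m\phi_m(\by)\beta_m+\alpha_m(\nabla\phi_m)\beta_m+\alpha_m\phi_m(\bx)h_m\big).
\]
Each of these five sums is the product of a row, a block diagonal matrix and a column, and has norm at most $\|h\|$. This proves the claim.

In particular $q_k$ is operator $3$-Lipschitz. Hence $1/(q_k+\delta)$ is bounded by $1/\delta$ and is operator $3/\delta^2$-Lipschitz. A functional in the unit ball of $W^*$ is given by vectors $c_m\in\ell_2^m$ with $|c_m|\le1$, and its value at $s_\delta(x)$ is
\[
\sum_mx(m)^2\sum_{k\le m}c_m(k)x(k)\frac1{q_k+\delta}.
\]
By two applications of the claim, this function is operator Lipschitz with a constant depending only on $\delta$.
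\end{proof}

\subsection{Gluing the scales}

\begin{lemma}\label{LemCutoff}
There is $\psi:H\to[0,1]$, with $\psi(x)=1$ for $|x|\le1$ and $\psi(x)=0$ for $|x|\ge2$, such that $x\mapsto\psi(x)x$ is an operator Lipschitz map $H\to H$.
\end{lemma}

\begin{proof}
Let $w(x)=(1+|x|^2)^{-1}$. Then
\[
\nabla w=-w(\bx)\sum_m(h_m\beta_m+\alpha_mh_m)\,w(\by).
\]
Since $|x|w(x)\le1/2$ and $|x|^2w(x)\le1$, we get $\|\nabla w\|\le\|h\|$ and $\|\diag(|x_i|)\nabla w\|\le2\|h\|$. By the product rule, the bounded map $x\mapsto w(x)x$ is operator $3$-Lipschitz. Choose a smooth compactly supported $\chi:\R\to\R$ with $0\le t\chi(t)\le1$, such that $\chi(t)=0$ for $t\le1/5$ and $t\chi(t)=1$ on $[1/2,1]$. It is operator Lipschitz, by Fourier inversion and the estimate $\|\nabla e^{it(\cdot)}\|\le|t|\,\|\nabla\Id\|$ (see \cite[Section 1.1]{AP16}). By the product rule again, $\psi=w\cdot(\chi\circ w)$ is as required.
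\end{proof}

Put $z_0(x)=0$ and $z_k(x)=\psi(8^{-k}x)x$ for $k\ge1$. By scaling, all these maps are operator $L_0$-Lipschitz for a single constant $L_0$.

\begin{lemma}\label{LemGlue}
Let $\phi_1,\dots,\phi_N:H\to\R$ be operator $L$-Lipschitz with $|\phi_j(x)|\le|x|$, and let $N\le2^l$. Suppose there are $0<r_1<\dots<r_N$ such that $\phi_j(x)=0$ for $|x|>r_j$ and $\phi_{j+1}(x)=0$ for $|x|<4r_j$. Then $\sum_j\phi_j$ is operator $(L+3l)$-Lipschitz.
\end{lemma}

\begin{proof}
Fix a configuration. Let $b$ be a submatrix of $a$ whose rows satisfy $|x_i|\le r$ and whose columns satisfy $|y_j|\ge2r$, and put $\gamma=\|b\diag(|y_j|)\|$. Then $2r\|b\|\le\gamma$, and $\gamma=\|b\diag(y_j)\|_{\rm row}\le\|h\|+r\|b\|$. Therefore
\begin{equation}\label{EqSeparated}
r\|b\|\le\|h\|\quad\text{and}\quad\|b\diag(|y_j|)\|\le2\|h\|.
\end{equation}

We argue by induction on $l$. Split the sum into two halves $F_1+F_2$, where $F_1$ vanishes for $|x|>r$ and $F_2$ vanishes for $|x|<4r$. The functions $\phi_j$ are nonzero on disjoint sets, so $|F_1(x)|,|F_2(x)|\le|x|$. Divide the rows and the columns according to whether their points have norm at most $2r$ or not. The two diagonal blocks of $\nabla(F_1+F_2)$ are blocks of $\nabla F_1$ and $\nabla F_2$. So the diagonal part has norm at most $(L+3(l-1))\|h\|$.

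The block with $|x_i|\le2r<|y_j|$ is $[a_{ij}F_1(x_i)]-[a_{ij}F_2(y_j)]$. The first matrix lives on the rows with $|x_i|\le r$, and the second on the columns with $|y_j|\ge4r$. By \eqref{EqSeparated}, used with $r$ and with $2r$, their norms are at most $\|h\|$ and $2\|h\|$. The remaining block is estimated in the same way, using the column norm. So the off-diagonal part has norm at most $3\|h\|$.
\end{proof}

Let $V$ be the Banach space of sequences $z=(z_k)_{k\ge0}$ in $H$ with $z_0=0$ and
\[
\|z\|=\sup_{k_0<\dots<k_N}\Big(\sum_{j=1}^N|z_{k_j}-z_{k_{j-1}}|^{3/2}\Big)^{2/3}<\infty .
\]

\begin{lemma}\label{LemVariation}
\begin{enumerate}[(a)]
\item The map $x\mapsto(z_k(x))_k$ from $H$ to $\MIN(V)$ is operator Lipschitz.
\item $V$ is separable and its elements are convergent sequences. A bounded operator $u:\ell_2\to V$ is compact if all its coordinates $u_k:\ell_2\to H$ are compact.
\end{enumerate}
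\end{lemma}

\begin{proof}
(a) The functionals $z\mapsto\sum_j\langle c_j,z_{k_j}-z_{k_{j-1}}\rangle$ with $\sum_j|c_j|^3\le1$ norm $V$. So we need a uniform bound for the operator Lipschitz constant of $\sum_j\phi_j$, where $\phi_j(x)=\langle c_j,z_{k_j}(x)-z_{k_{j-1}}(x)\rangle$. The function $\phi_j$ is operator $2L_0|c_j|$-Lipschitz and satisfies $|\phi_j(x)|\le|c_j||x|$. It vanishes for $|x|\ge r_j:=2\cdot8^{k_j}$, while $\phi_{j+2}$ vanishes for $|x|\le8^{k_{j+1}}$, and $8^{k_{j+1}}\ge4r_j$. Thus Lemma~\ref{LemGlue} applies to any set of indices of the same parity.

Order the indices of one parity by decreasing $|c_j|$, and divide them into consecutive groups of sizes $1,2,4,\dots$. In the group of size at most $2^l$ we have $|c_j|\le2^{-l/3}$. So $\sum_j\phi_j$ is operator Lipschitz with constant $2\sum_{l\ge0}2^{-l/3}(2L_0+3l)$.

(b) For an interval $I$ of indices, let $\|z\|_I$ be the above supremum restricted to $I$. If a family of intervals overlaps at most at endpoints, then $\sum_I\|z\|_I^{3/2}\le\|z\|^{3/2}$. Hence $\|z\|_{[m,\infty)}\to0$. So $z$ converges, and the eventually constant sequences are dense in $V$.

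Suppose that $u$ is not compact. There are $\eps>0$ and an orthonormal sequence $(f_n)$ with $\|uf_n\|\ge2\eps$. Each coordinate of $uf_n$ tends to $0$. Passing to a subsequence, we find $m_1<m_2<\cdots$ and $v_n\in V$ with $\|v_n-uf_n\|\le2^{-n}\eps$, such that $v_n$ vanishes on $[0,m_n]$ and is constant on $[m_{n+1},\infty)$. For $n\le N$, the sum $v_1+\dots+v_N$ differs from $v_n$ by a constant on $[m_n,m_{n+1}]$. Therefore
\[
\eps N^{2/3}\le\|v_1+\dots+v_N\|\le\|u\|N^{1/2}+\eps
\]
for all $N$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmExample}]
Consider the separable Banach space
\[
Z=\{(z,w)\in V\oplus\ell_1(W): z_k=16^kPw_k\text{ for all }k\ge1\}
\]
and the contraction $Q:Z\to H$ given by $Q(z,w)=\lim_kz_k$. We make $Z$ an operator space through the isometric embedding $\zeta\mapsto(\zeta,Q\zeta)$ into $\MIN(Z)\oplus H$. Then $Q$ is completely contractive. Define $\sigma:H\to Z$ by
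\[
\sigma(x)=\Big((z_k(x))_{k\ge0},\ \big(16^{-k}s(z_k(x))\big)_{k\ge1}\Big).
\]
The first component is operator Lipschitz into $\MIN(V)$ by Lemma~\ref{LemVariation}(a). Since $|z_k(x)|\le2\cdot8^k$, Lemma~\ref{LemSection} shows that $16^{-k}s\circ z_k$ is operator uniformly continuous and bounded by $6\cdot2^{-k}$. So the second component is a uniformly convergent series of operator uniformly continuous maps into $\MIN(\ell_1(W))$. Finally, $Q\circ\sigma=\Id_H$. Hence $\sigma$ is operator uniformly continuous.

Let $X=H\oplus\ker Q$. The maps
\[
(x,\zeta)\in X\mapsto\sigma(x)+\zeta\in Z\quad\text{and}\quad\zeta\in Z\mapsto\big(Q\zeta,\ \zeta-\sigma(Q\zeta)\big)\in X
\]
are operator uniformly continuous and inverse to each other.

Let $u:\ell_2\to Z$ be a bounded operator. The space $\ell_1(W)$ is an $\ell_1$-sum of finite dimensional spaces, so it has the Schur property, and the second component of $u$ is compact. By the equations defining $Z$, every coordinate of the first component is then compact. By Lemma~\ref{LemVariation}(b), $u$ is compact. Thus $Z$ contains no copy of $\ell_2$, whereas $X$ does. This proves the first assertion, with $Y=Z$.

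For the second, let $U=\MIN(\ell_2(X\oplus Z))$. The spaces $X\oplus U$ and $Z\oplus U$ are operator uniformly homeomorphic, and both are isomorphic to $U$ as Banach spaces. Suppose that a linear map $u=(u_1,u_2):H\to Z\oplus U$ satisfies $\|h\|\le\|uh\|\le K\|h\|$ on $M_n(H)$. Since $u_1$ is compact, there are orthonormal vectors $f_1,\dots,f_n$ with $\sum_i\|u_1f_i\|\le1$. Let $h$ be the column with entries $f_i$. Then $\|h\|\ge\sqrt n$ and $\|u_1h\|\le1$, while $\|u_2h\|\le\|u_2\|\le K$ because $U$ is minimal. So $\sqrt n\le K$. Hence $H$, and with it $X\oplus U$, does not almost completely $\R$-isomorphically embed into $Z\oplus U$.

For $\K=\C$, take complexifications. The complexification of a real operator space is completely $\R$-isomorphic to its square \cite{RuanC}. The homeomorphisms above pass to squares. Every bounded operator $\ell_2\to Z\oplus Z$ is compact and $U\oplus U$ is minimal, so the two obstructions pass to squares as well.
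\end{proof}

The homeomorphism just constructed is not claimed to be operator Lipschitz. Separable Banach spaces can be Lipschitz equivalent without being isomorphic \cite{OpenAI}, and Theorem~\ref{ThmRigid} excludes the operator version of this phenomenon only for weakly sequentially complete spaces.

\begin{question}
Suppose that there is a bijection of finite operator distortion between two separable operator spaces. Must they be completely $\R$-isomorphic?
\end{question}

\end{document}
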